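\documentclass[10pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{exmp}{Example}[section]
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\var}{\mathsf{var}}
\newcommand{\lev}{\mathrm{lev}}
\newcommand{\sig}{\mathrm{sig}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\sech}{sech}

\title{Sparsistency and Efficient Inference in Generalized Linear Models
from a Nearly Linear Number of Samples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
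Guarantees of sparsistency and asymptotic normality for $M$-estimators in
generalized linear models typically require a sample size that is quadratic, or
larger, in the number of unknown coefficients. For least squares, a nearly linear
sample size is enough. We show that this gap is not inherent in the models. For any
canonical generalized linear model with natural parameters in a compact set, and any
design whose leverage scores are $o(1/\log^3 n)$, we give a one-pass algorithm whose
output is within total variation distance $1/n$ of a Gaussian vector. This vector is
centered exactly at the true parameter, and its covariance is known. Consequently,
every linear contrast has an asymptotically normal and efficient estimator as soon as
$p\log^3 n=o(n)$ in a balanced design. We also obtain sparsistency for logistic
regression at the optimal sample size and signal strength up to logarithmic factors,
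without an irrepresentability condition, and entrywise recovery of the
Sherrington--Kirkpatrick model from $p^{1+o(1)}$ samples at every fixed temperature.
\end{abstract}

\section{Introduction}
We study the estimation of individual coefficients in high-dimensional generalized
linear models (GLMs). Two basic tasks depend on it. One is to decide which
coefficients are non-zero, and an estimator that does so reliably is called
\emph{sparsistent}. The other is to attach a confidence interval to a coefficient or
to a linear contrast. Both call for errors of order $n^{-1/2}$ in prescribed
directions, which an $\ell_2$ error bound does not provide.

In linear regression these tasks are well understood. With Gaussian noise, least
squares is exactly Gaussian and exactly centered for every design of full rank. The
support of an $s$-sparse vector in $\R^p$ can be found from order $s\log p$ samples
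\cite{Wainwright2009,Zhang2013}. The theory for non-linear models is much weaker.
The general theorem of Li, Scarlett, Ravikumar and Cevher \cite{Li2014} gives
sparsistency for $n\gg K^2s^2\log p$, where $K$ bounds a third derivative of the
loss. For logistic regression with $\pm1$ covariates this reads $n\gg s^4\log p$.
The analysis of non-convex penalties in \cite{Loh2017} needs order $s^3\log p$
samples. In models without sparsity, the classical normality results for maximum
likelihood need $n\gg p^2$ \cite{Portnoy1988,He2000}.

These restrictions have a common source. An $M$-estimator with $p$ free parameters
has a bias of order $p/n$, which exceeds $n^{-1/2}$ once $p\gg\sqrt n$. This happens
even for $p$ unrelated binomial log-odds, so a better bound on the Taylor remainder
cannot remove it. The question is whether any estimator can avoid it, for general
designs, when $p$ is close to $n$.

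We answer this question in the affirmative. Our main result (Theorem~\ref{thm:main})
turns GLM data with Gram matrix $G$ into a random vector whose law is
\[
N\big(\beta^*,\,C\log(n/\delta)\,G^{-1}\big)
\]
up to an error $\delta$ in total variation. The only requirement on the design is
that its leverage scores be below a constant multiple of $\log^{-3}(n/\delta)$. The
method does not estimate the bias. It runs a Markov chain, driven by the data, that
leaves a Gaussian law centered at the unknown $\beta^*$ exactly invariant. The main
work is to show that this chain mixes within one pass over the data. We derive from
it efficient inference, support recovery for fixed designs, sparsistency for $p\gg n$,
and a nearly optimal sample bound for learning spin glasses.

The closest general result that we know of is that of Lin, Su, Mou, Ding and
Wainwright \cite{Lin2024}, who show that the jackknife extends $\sqrt n$-consistency
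to roughly $p\ll n^{2/3}$. The regime $p\asymp n$ has been analyzed for Gaussian
covariates \cite{Sur2019,Zhao2022}. Corrections of arbitrary fixed order are
developed in \cite{Koltchinskii2021} for normal models and in \cite{Bonhomme2024} for
likelihood models with incidental parameters. We know of no earlier estimator that is
$\sqrt n$-consistent for every contrast, under a leverage condition alone, with $p$
within a polylogarithmic factor of $n$. The identity behind our chain has
predecessors in \cite{Stefanski1987,Bolsinova2022}, which we describe in
Section~\ref{sec:exchange}.

Section~\ref{sec:setup} fixes the model. Section~\ref{sec:exchange} introduces the
basic update and the condition that we place on the responses, and
Section~\ref{sec:examples} checks this condition in examples. The algorithm and the
main theorem appear in Section~\ref{sec:main}, and four consequences in
Section~\ref{sec:appl}. Section~\ref{sec:disc} discusses limitations and open
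problems. The longer proofs are in the appendices.

\section{Problem Setup}\label{sec:setup}
Let $h$ be a known measure on $\R$ that is not concentrated at one point. Put
$A(a)=\log\int e^{ay}h(dy)$ and, whenever $A(a)<\infty$,
\[
P_a(dy)=e^{ay-A(a)}h(dy).
\]
Given fixed vectors $x_1,\dots,x_n\in\R^p$, we observe independent responses
\begin{equation}\label{eq:model}
Y_i\sim P_{a_i},\qquad a_i=\ip{x_i}{\beta^*},
\end{equation}
where $\beta^*\in\R^p$ is unknown. Random designs are covered by conditioning. We
assume that $G=\sum_i x_ix_i^T$ is invertible, and define the maximal leverage
\[
\lev=\max_i\; x_i^TG^{-1}x_i .
\]
One always has $p/n\le\lev\le1$. We call a design \emph{balanced} if $\lev=O(p/n)$.
This holds, for instance, if its entries are bounded and $G/n$ has eigenvalues bounded
away from zero. The case $p>n$ is treated in Section~\ref{sec:sparse}.

Our estimators are randomized. We count an arithmetic operation or a draw from a
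one-dimensional distribution as one step.

\begin{defn}[Sparsistency]
A sequence of estimators $\hat\beta_n$ is \emph{sparsistent} if
$\PP\{\mathrm{supp}\,\hat\beta_n=\mathrm{supp}\,\beta^*\}\to1$.
\end{defn}

\subsection*{Notations and Basic Definitions}
We write $\norm{\cdot}$ for the Euclidean and spectral norms, and $\preceq$ for the
semidefinite order. The relative entropy, chi-squared divergence and total variation
distance are $D(\cdot\|\cdot)$, $\chi^2(\cdot\|\cdot)$ and $d_{\rm TV}$. We
abbreviate relative entropy with respect to the standard Gaussian law by $D(\nu)$.
The symbol $\varphi$ denotes both $N(0,1)$ and its density, and
$\sig(t)=1/(1+e^{-t})$. The letters $c,C$ denote positive constants that may change
from line to line. They are universal unless we say otherwise.

\section{The Exchange Step and the Spread Condition}\label{sec:exchange}
For $t\in\R$ and $v>0$, let $P_{t,v}$ be the probability measure proportional to
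$e^{ty-vy^2/2}h(dy)$. It is well defined for every $t$, and we write $\mu_v(t)$ for
its mean.

\begin{defn}[Exchange step]
Let $\Sigma$ be positive definite. Given a state $\xi\in\R^p$ and an observation
$(x,Y)$ with $x\neq0$, put $v=x^T\Sigma x$, draw
\[
Y'\sim P_{\ip{x}{\xi}+vY,\;v},
\]
and return $\xi^+=\xi+(Y-Y')\Sigma x$.
\end{defn}

This resembles a stochastic gradient step in which the fitted mean has been replaced
by a simulated response. The following property is exact in every dimension.

\begin{prop}\label{prop:inv}
If $\xi\sim N(\beta,\Sigma)$ and $Y\sim P_{\ip{x}{\beta}}$ are independent, then
$\xi^+\sim N(\beta,\Sigma)$. Moreover, the conditional law of $Y$ given
$t=\ip{x}{\xi}+vY$ is $P_{t,v}$.
\end{prop}
\begin{proof}
Let $T=\xi+Y\Sigma x$, so that $\ip{x}{T}=t$. The density of $(T,Y)$ with respect to
$dT\,h(dy)$ is proportional to
\[
\exp\Big(-\tfrac12\norm{\Sigma^{-1/2}(T-\beta-y\Sigma x)}^2+y\ip{x}{\beta}\Big)
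=\exp\Big(-\tfrac12\norm{\Sigma^{-1/2}(T-\beta)}^2\Big)\,e^{y\ip{x}{T}-vy^2/2}.
\]
Hence $Y$ has law $P_{t,v}$ given $T$, and $(T,Y')$ has the same law as $(T,Y)$.
Therefore $\xi^+=T-Y'\Sigma x$ has the same law as $\xi=T-Y\Sigma x$.
\end{proof}

This sufficiency calculation is the one behind the conditional scores of Stefanski
and Carroll \cite{Stefanski1987}, with the Gaussian error placed on the parameter
instead of the covariate. The idea of exchanging an observed outcome for a simulated
one, so that an online estimate has a known invariant law, appears in the Urnings
rating system for paired comparisons \cite{Bolsinova2022}.

Invariance alone is of no use, since we cannot start from $N(\beta^*,\Sigma)$. What we
add is a way to reach this law from an uninformed start using nearly linearly many
observations. For that, the responses must be sufficiently random.

\begin{defn}[Spread condition]
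Let $L,b\ge1$ and $\kappa\in(0,1]$. The model \eqref{eq:model} satisfies the
\emph{$(L,b,\kappa)$-spread condition} if, for every $i$, we have $|a_i|\le L$ and two
independent draws $Y,\bar Y$ from $P_{a_i}$ satisfy
\[
\PP\{1/b\le|Y-\bar Y|\le b\}\ge\kappa .
\]
\end{defn}

\section{Examples}\label{sec:examples}
\begin{exmp}[Logistic regression]\label{ex:logit}
Let $h$ be counting measure on $\{0,1\}$. If $|a_i|\le L$, the spread condition holds
with $b=1$ and $\kappa=e^{-L}/2$. The exchange step needs one coin flip: $Y'=1$ with
probability $\sig(\ip{x}{\xi}+v(Y-\frac12))$.
\end{exmp}

\begin{exmp}[Gamma regression]
Let $h(dy)=y^{k-1}dy$ on $(0,\infty)$, with known shape $k>0$. Then $P_a$ is the law
of $\Gamma/|a|$ for $a<0$, where $\Gamma$ is a standard gamma variable of shape $k$.
If $a_i\in[-L,-1/L]$, the condition holds with $b=2L$ and
$\kappa=\PP\{\frac12\le|\Gamma-\bar\Gamma|\le2\}$, where $\bar\Gamma$ is an
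independent copy.
\end{exmp}

\begin{exmp}[A general family]\label{ex:general}
Suppose that all $a_i$ lie in a compact interval $I$ in the interior of
$\{A<\infty\}$. Fix $a_0\in I$. For large $b$, two draws from $P_{a_0}$ lie in
$[-b/2,b/2]$ and differ by at least $1/b$ with positive probability. On this bounded
set, $dP_a/dP_{a_0}$ is bounded below uniformly over $a\in I$. So the condition holds
with constants depending only on $h$ and $I$. This covers the Poisson, binomial,
negative binomial and inverse Gaussian models with canonical link.
\end{exmp}

\section{Deterministic Sufficient Conditions}\label{sec:main}
The algorithm has two parameters, $L$ and $m$.

\medskip
\noindent\textbf{Algorithm.} Set $\Sigma=mG^{-1}$ and draw $\xi\sim N(0,\Sigma)$.
Repeat the following $N=\lfloor n/16\rfloor$ times. Draw $i$ uniformly from
$\{1,\dots,n\}$, and toss a coin that shows heads with probability $m^{-2}$. If $i$
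has been drawn before, or if $x_i=0$, do nothing. Otherwise:
\begin{enumerate}
\item \emph{(Reset)} If $|\ip{x_i}{\xi}|>4L$, move $\xi$ along $\Sigma x_i$ until
$\ip{x_i}{\xi}$ equals a fresh uniform point of $[-L,L]$.
\item \emph{(Exchange)} On tails, apply the exchange step with $(x_i,Y_i)$.
\item \emph{(Dither)} On heads, add $\zeta\,\Sigma x_i$ to $\xi$, where
$\zeta\sim N(0,m)$, and then replace $\Sigma$ by $\Sigma+m\Sigma x_ix_i^T\Sigma$.
\end{enumerate}
At the end, if $\Sigma\preceq2mG^{-1}$, add an independent $N(0,2mG^{-1}-\Sigma)$
vector to $\xi$. Output $\tilde\beta=\xi$.
\medskip

Each response is read at most once, and the running time is $O(np^2)$.

\begin{thm}\label{thm:main}
There is a universal constant $C_0$ with the following property. For
$\delta\in(0,1/2)$, the output of the algorithm satisfies
\[
d_{\rm TV}\big(\mathrm{law}(\tilde\beta),\;N(\beta^*,2mG^{-1})\big)\le\delta
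\]
whenever the following conditions hold.
\begin{enumerate}
\item \emph{(Spread)} The model satisfies the $(L,b,\kappa)$-spread condition.
\item \emph{(Variance inflation)} $m\ge\kappa^{-1}e^{C_0bL}\log(n/\delta)$.
\item \emph{(Leverage)} $\lev\le m^{-3}$.
\end{enumerate}
\end{thm}

For a balanced design and fixed $(L,b,\kappa)$, the theorem applies as soon as
$n\ge Cp\log^3(n/\delta)$. Since $n\ge p$ is needed for identifiability, this is
optimal up to the logarithmic factor. Nothing is assumed about the condition number or
the higher moments of the design.

The proof tracks the relative entropy between the law of $\xi$ and
$N(\beta^*,\Sigma)$. Each round acts along one line. On that line, the exchange step
dissipates entropy except in two situations. The state may be far from the truth,
which the reset repairs. Or the discrepancy may be periodic, with period equal to the
jump size, which the rare dither removes at a negligible cost in variance. A
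Brascamp--Lieb inequality then converts contraction along random lines into
contraction in $\R^p$ at a rate of order $m/n$ per round.

We prove a stronger statement, which also allows for misspecification.

\begin{prop}\label{prop:robust}
Assume the conditions of Theorem~\ref{thm:main}, but let the independent responses
have laws $P_i\ge\frac12P_{a_i}$. Put $\chi^2=\sum_i\chi^2(P_i\|P_{a_i})$. There is an
event $\cE$, determined by the indices and the heads-or-tails coins, such that
$\PP\,\cE\ge1-\delta/2$ and
\[
D\big(\mathrm{law}(\tilde\beta\mid\cE)\,\big\|\,N(\beta^*,2mG^{-1})\big)
\le\delta^2/2+\chi^2 .
\]
\end{prop}

Theorem~\ref{thm:main} follows from the case $\chi^2=0$ and Pinsker's inequality.

\section{Applications}\label{sec:appl}
We now give four consequences. The second is immediate, and the other three are proved
in Appendix~\ref{app:appl}.

\subsection{Efficient Inference}
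The logarithmic factor in the covariance can be removed by one correction step. The
key fact is that, when $\xi$ is exactly Gaussian, Proposition~\ref{prop:inv} makes
the residual $Y_i-\mu_{v_i}(\ip{x_i}{\xi}+v_iY_i)$ exactly centered. Let
$H=\sum_iA''(a_i)x_ix_i^T$ be the Fisher information matrix.

\begin{cor}\label{cor:eff}
Fix $h$ and a known compact interval $I$ in the interior of $\{A<\infty\}$. Consider
any sequence of models \eqref{eq:model} with all $a_i\in I$ and
$\lev\cdot\log^3n\to0$. There are estimators $\hat\beta$ and $\hat H$, computable in
time $O(np^2)$, such that for every deterministic sequence of non-zero $w\in\R^p$,
\[
\frac{\ip{w}{\hat\beta-\beta^*}}{\sqrt{w^TH^{-1}w}}\to N(0,1)\ \text{in distribution},
\qquad
\frac{w^T\hat H^{-1}w}{w^TH^{-1}w}\to1\ \text{in probability}.
\]
\end{cor}

The variance $w^TH^{-1}w$ is the Cram\'er--Rao bound. For balanced designs, Wald
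intervals of the classical length are therefore available when $p\log^3n=o(n)$. This
should be compared with $p\ll n^{1/2}$ for maximum likelihood \cite{He2000} and
$p\ll n^{2/3}$ for the jackknife \cite{Lin2024}.

\subsection{Support Recovery with a Fixed Design}
\begin{cor}\label{cor:fixed}
Under the conditions of Theorem~\ref{thm:main}, put
$t_j=2\sqrt{m(G^{-1})_{jj}\log(2p/\delta)}$ and
$\hat\beta_j=\tilde\beta_j\mathbf 1\{|\tilde\beta_j|>t_j\}$. If $|\beta_j^*|>2t_j$ on
the support of $\beta^*$, then $\mathrm{sign}\,\hat\beta=\mathrm{sign}\,\beta^*$ with
probability at least $1-2\delta$.
\end{cor}
\begin{proof}
Under $N(\beta^*,2mG^{-1})$, the error in coordinate $j$ exceeds $t_j$ with
probability at most $\delta/p$.
\end{proof}

For bounded covariates with $G\succeq cnI$, a minimal signal of order
$\log(n/\delta)/\sqrt n$ is thus enough, whatever the sparsity. The beta-min condition
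in \cite{Li2014} grows with $\sqrt s$, and is accompanied there by an
irrepresentability condition.

\subsection{Sparse Logistic Regression}\label{sec:sparse}
We next let $p$ be much larger than $n$. Let $(x_i,Y_i)$ be i.i.d., with
$\PP\{Y_i=1\mid x_i\}=\sig(\ip{x_i}{\beta^*})$. Suppose that $\beta^*$ has at most
$s$ non-zero entries, where $s\ge1$, and let $\beta_{\min}$ be their least magnitude.
For a known constant $B$, assume that
\[
\E x_i=0,\qquad \E x_ix_i^T\succeq I/B,\qquad
\E e^{\ip{u}{x_i}}\le e^{B\norm u^2}\ \ (u\in\R^p),\qquad \norm{\beta^*}\le B .
\]

\begin{cor}\label{cor:sparse}
If $s\log^8(np)=o(n)$ and $\beta_{\min}\ge2\log^2(np)/\sqrt n$, then there is a
polynomial-time estimator that recovers $\mathrm{sign}\,\beta^*$ with probability
tending to one. In particular, it is sparsistent.
\end{cor}

Up to logarithmic factors, the conditions are $n\ge s$ and
$\beta_{\min}\ge n^{-1/2}$, and neither can be relaxed. They allow coefficients of
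size $s^{-1/2}$ to be selected from $s\,\mathrm{polylog}(np)$ samples. No
irrepresentability or mutual coherence condition is imposed.

\subsection{Graphical Model Learning}
Consider $n$ independent samples from the spin glass
\[
\PP_J(\sigma)\propto\exp\Big(\sum_{j<k}J_{jk}\sigma_j\sigma_k+\sum_k\eta_k\sigma_k\Big),
\qquad\sigma\in\{\pm1\}^p .
\]
Here $J$ is symmetric with zero diagonal, and $J_{jk}=\alpha_{jk}g_{jk}$. The
$g_{jk}$, $j<k$, are independent standard Gaussian or Rademacher variables. The
deterministic numbers $\alpha_{jk}$ and $\eta_k$ are unknown, and satisfy
$\sum_j\alpha_{jk}^2\le B^2$ and $|\eta_k|\le B$ for a known $B\ge1$. The
Sherrington--Kirkpatrick (SK) model is the case in which all $\alpha_{jk}$ equal the
inverse temperature divided by $\sqrt p$.

\begin{cor}\label{cor:sk}
Let $\delta\in(0,1/2)$ and $\Xi=\exp\{C(B^2+B\sqrt{\log(np/\delta)})\}$, with $C$ a
sufficiently large universal constant. If $n\ge\Xi p$, a polynomial-time estimator
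satisfies
\[
\max_{j\neq k}|\hat J_{jk}-J_{jk}|\le\Xi/\sqrt n
\]
with probability at least $1-\delta$ over $J$, the samples and the estimator.
\end{cor}

At every fixed temperature, $p^{1+o(1)}$ samples therefore determine each SK coupling
to within $o(p^{-1/2})$. For Rademacher couplings they determine all the signs. The
exponent is optimal, since the data have $np$ bits and the signs have $\binom p2$.
Polynomial sample bounds were previously obtained at high temperature in
\cite{Gaitonde2024} and at low temperature in \cite{Chandrasekaran2024}. The bound for
exact recovery in the latter work is at least quadratic in $p$.

\section{Discussion}\label{sec:disc}
Theorem~\ref{thm:main} can be read as a comparison of experiments. Let $X$ be the
design matrix, let $\Pi$ project onto its column space, and let $g\sim N(0,I_n)$. Then
$X\tilde\beta+\sqrt{2m}\,(I-\Pi)g$ is within $\delta$ of $N(X\beta^*,2mI_n)$ in total
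variation. Every guarantee for the Gaussian linear model therefore transfers to the
GLM with the same design, at the price of a logarithmic factor in the noise variance.
The asymptotic equivalence of Grama and Nussbaum \cite{Grama1998} loses no such
factor, but it concerns smooth regression functions.

Our estimators are not $M$-estimators, and we make no claim that $\ell_1$-regularized
maximum likelihood itself attains these bounds. The powers of the logarithm have not
been optimized, and the case of arbitrary designs with $p$ proportional to $n$
remains open.

The exchange step relies on the canonical link and on a known base measure. It would
be useful to have a counterpart for other links, such as the probit. For $p>n$ we have
treated only logistic regression with sub-Gaussian covariates. We do not know whether
a restricted eigenvalue condition alone is enough.

\appendices
\section{Auxiliary Results}\label{app:aux}
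We use the chain rule, joint convexity and data processing for relative entropy, and
the following published results.
\begin{itemize}
\item \emph{Gaussian log-Sobolev inequality} \cite{Gross1975}. Put
$\Phi(t,u)=t\log(t/u)-t+u\ge0$. For Lipschitz $g$ and $u=\int g^2d\varphi$, we have
$\int\Phi(g^2,u)\,d\varphi\le2\int(g')^2d\varphi$.
\item \emph{Transport inequality} \cite{Talagrand1996}. A vector $\xi$ with law $\nu$
can be coupled with $\xi^\circ\sim N(\beta,\Sigma)$ so that
$\E\norm{\xi-\xi^\circ}^2\le2\norm\Sigma\,D(\nu\|N(\beta,\Sigma))$.
\item \emph{Matrix Chernoff bounds} \cite{Tropp2012}. Let $S$ be a sum of independent
positive semidefinite $p\times p$ matrices of norm at most $R$. If
$\E S\preceq\mu I$ and $t\ge1$, then
$\PP\{\norm S\ge t\mu\}\le p(e^{t-1}/t^t)^{\mu/R}$. If $\E S\succeq\mu I$, then
$\PP\{S\not\succeq\mu I/2\}\le pe^{-\mu/(8R)}$.
\end{itemize}

The first lemma is an entropic Brascamp--Lieb inequality; see \cite{Carlen2009}. We
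include the short proof.

\begin{lem}\label{lem:BL}
Let $\nu$ be a law on $\R^p$ with $D(\nu)<\infty$. Let $e_i$ be unit vectors and let
$v_i\ge0$ satisfy $\sum_iv_ie_ie_i^T\succeq\lambda I$. If $\nu^{(i)}$ is the projection
of $\nu$ onto $e_i^\perp$, then
\[
\sum_iv_i\big(D(\nu)-D(\nu^{(i)})\big)\ge\lambda D(\nu).
\]
\end{lem}
\begin{proof}
Let $\nu_t$ be the Ornstein--Uhlenbeck evolution of $\nu$, with density $f_t$ relative
to the standard Gaussian law. By de Bruijn's identity,
$D(\nu)=\int_0^\infty\E_{\nu_t}\norm{\nabla\log f_t}^2dt$. Projection commutes with
the evolution, and the score of a projection is the conditional expectation of the
projected score. Jensen's inequality therefore gives
$D(\nu)-D(\nu^{(i)})\ge\int_0^\infty\E_{\nu_t}\ip{e_i}{\nabla\log f_t}^2dt$. Multiply
by $v_i$ and sum.
\end{proof}

\begin{lem}\label{lem:lattice}
Let $0<\epsilon\le1$ and $z_k=z_0+k\epsilon$ for $k\in\mathbb Z$. If $f\ge0$ vanishes
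outside $[-R,R]$, then
\[
\inf_{u>0}\sum_k\varphi(z_k)\Phi(f(z_k),u)\le\frac{Ce^{R\epsilon}}{\epsilon^2}
\sum_k\min\{\varphi(z_k),\varphi(z_{k+1})\}
\big(\sqrt{f(z_{k+1})}-\sqrt{f(z_k)}\big)^2 .
\]
\end{lem}
\begin{proof}
Let $g\ge0$ be the piecewise linear function with $g(z_k)=\sqrt{f(z_k)}$, and put
$u=\int g^2d\varphi$. We may assume $u>0$. Up to universal factors, $\Phi(t^2,u)$
equals $(t-\sqrt u)^2\log(e+t^2/u)$ for $t\ge0$. This follows by scaling to $u=1$ and
checking the limits $t\to0,1,\infty$.

Take a node $z_k$ and an adjacent cell. On the half of the cell next to $z_k$ we have
$g\ge g(z_k)/2$. Since $g$ is affine there, the average of $(g-\sqrt u)^2$ over this
half is at least $(g(z_k)-\sqrt u)^2/4$. Hence $\Phi(f(z_k),u)$ is at most $C$ times
the average of $\Phi(g^2,u)$ over the cell. Choose the cell on the side of the origin,
on which $\varphi\ge e^{-1/2}\varphi(z_k)$. No cell is chosen more than twice, so
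\[
\epsilon\sum_k\varphi(z_k)\Phi(f(z_k),u)\le C\int\Phi(g^2,u)\,d\varphi
\le C\int(g')^2d\varphi .
\]
A cell on which $g'\ne0$ has an endpoint in $[-R,R]$. On such a cell, $\varphi$ varies
by a factor of at most $e^{R\epsilon+1}$. Bounding the last integral cell by cell
gives the claim.
\end{proof}

\begin{lem}\label{lem:var}
Let $(Z_i)$ be a centered Gaussian vector with variances $v_i>0$ and covariance matrix
of norm at most $M$. If $\E f_i(Z_i)=0$ for all $i$, then
$\var\sum_if_i(Z_i)\le M\sum_i\E f_i(Z_i)^2/v_i$.
\end{lem}
\begin{proof}
Let $K$ and $Q$ be the covariance and correlation matrices. Let $f_{ik}$, $k\ge1$, be
the coefficients of $f_i$ in the orthonormal Hermite polynomials of
$Z_i/\sqrt{v_i}$. The variance equals
\[
\sum_{k\ge1}\sum_{i,j}\frac{f_{ik}}{\sqrt{v_i}}\frac{f_{jk}}{\sqrt{v_j}}\,
K_{ij}Q_{ij}^{k-1}.
\]
The matrix $(Q_{ij}^{k-1})$ is positive semidefinite with unit diagonal. Its Schur
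product with $MI-K$ is therefore positive semidefinite, that is,
$(K_{ij}Q_{ij}^{k-1})\preceq MI$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} and Proposition~\ref{prop:robust}}
Put $\Lambda=\log(n/\delta)$ and $\theta=c_0\kappa b^{-2}e^{-5bL}$, where
$c_0\le1/2$ is a small universal constant fixed in Lemma~\ref{lem:line}. By taking
$C_0$ large, we ensure that
\[
m\ge\max\{256/\theta,\,10b^2,\,L^2\}\,\Lambda .
\]
Note also that $n\ge p/\lev\ge pm^3$, so that $\Lambda\ge1$ and $N\ge n/32$.

We first analyze a single round, and then iterate. Suppose that a round starts with
$\Sigma\preceq2mG^{-1}$ and uses a fresh index $i$. Write $a=a_i$ and
$v=x_i^T\Sigma x_i\in(0,2m^{-2}]$. In the coordinates $\Sigma^{-1/2}(\xi-\beta^*)$,
the round changes only the component along the unit vector
$e_i=\Sigma^{1/2}x_i/\sqrt v$. This component is
\[
U=(\ip{x_i}{\xi}-a)/\sqrt v,
\]
and it is updated by a Markov kernel that does not involve the other components. Under
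the updated reference law $N(\beta^*,\Sigma)$, the other components are still standard
Gaussian and independent of $U$. The reference law of $U$ is $\varphi$ on tails and
$N(0,1+mv)$ on heads.

\begin{lem}\label{lem:line}
Let $U$ have law $\nu$ with $D(\nu)<\infty$, independently of $Y_i\sim P_i$. After the
round, the relative entropy of $U$ with respect to its reference law, averaged over
the coin, is at most
\[
(1-\theta v)D(\nu)+10e^{-9\Lambda}+2\chi^2(P_i\|P_a).
\]
\end{lem}

\begin{proof}
\emph{Step 1: the reset.} The reset acts on a set $O\subseteq\{|U|>3L/\sqrt v\}$.
Since $\varphi(O)\le e^{-9L^2/(2v)}$, any law supported on $O$ has relative entropy at
least $9L^2/(2v)$. The replacement law is uniform on a subinterval of
$[-2L/\sqrt v,2L/\sqrt v]$ of length $2L/\sqrt v\ge\sqrt{2\pi}$. Its relative entropy
is therefore at most $2L^2/v$.

Let $\alpha=\nu(O)$, let $\nu_{\rm in}$ be $\nu$ conditioned on $O^c$, and let $\nu_1$
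be the law after the reset. With $\mathsf H$ the binary entropy,
\[
D(\nu)\ge(1-\alpha)D(\nu_{\rm in})+\frac{9L^2\alpha}{2v}-\mathsf H(\alpha),
\qquad
D(\nu_1)\le(1-\alpha)D(\nu_{\rm in})+\frac{2L^2\alpha}{v}.
\]
Because $\mathsf H(\alpha)-\alpha M\le\log(1+e^{-M})$ for every $M$, we get
\begin{equation}\label{eq:reset}
D(\nu_1)\le D(\nu)+e^{-5L^2/(2v)}\le D(\nu)+e^{-9\Lambda}.
\end{equation}
The density $f=d\nu_1/d\varphi$ vanishes outside $[-R,R]$, where $R=5L/\sqrt v$.

\emph{Step 2: splitting the entropy.} Let $\epsilon\in[\sqrt v/b,b\sqrt v]$, so that
$\epsilon\le1$ and $R\epsilon\le5bL$. Let $D_\epsilon$ be the relative entropy between
the laws of $U\bmod\epsilon$ under $\nu_1$ and under $\varphi$. By the chain rule,
\[
D(\nu_1)-D_\epsilon=\int_0^\epsilon\inf_{u>0}\sum_k
\varphi(z+k\epsilon)\,\Phi(f(z+k\epsilon),u)\,dz .
\]
Lemma~\ref{lem:lattice} then gives
\begin{equation}\label{eq:fiber}
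D(\nu_1)-D_\epsilon\le\frac{Cb^2e^{5bL}}{v}\,\mathcal D_\epsilon,\qquad
\mathcal D_\epsilon:=\int\min\{\varphi(z),\varphi(z+\epsilon)\}
\big(\sqrt{f(z+\epsilon)}-\sqrt{f(z)}\big)^2dz .
\end{equation}
Let $\bar D\le D(\nu_1)$ be the supremum of $D_\epsilon$ over this range of
$\epsilon$. We show that the dither dissipates $\bar D$, and that the exchange
dissipates a fraction of $D(\nu_1)-\bar D$.

\emph{Step 3: the dither.} The new state is $U'=U+W$ with $W\sim N(0,mv)$, where
$mv\le1$. By the chain rule, the decrease in relative entropy equals the expected
relative entropy between the conditional laws of $U$ given $U'$, under $\nu_1$ and
under $\varphi$. The second of these laws is Gaussian, with variance
$\varsigma^2=mv/(1+mv)\ge mv/2$.

Consider any Gaussian law of variance at least $\varsigma^2$, reduced modulo
$\epsilon$. By its Fourier series, its density relative to the uniform law differs
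from one by at most
\[
2\sum_{k\ge1}e^{-2\pi^2k^2\varsigma^2/\epsilon^2}
\le2\sum_{k\ge1}e^{-\pi^2k^2m/b^2}\le\eta:=3e^{-9\Lambda}.
\]
Reduce both conditional laws modulo $\epsilon$, which cannot increase their relative
entropy. Replace the second by the uniform law, at a cost of at most $\eta$. By
convexity, the average over $U'$ is then at least the relative entropy of
$U\bmod\epsilon$ under $\nu_1$ with respect to the uniform law. This in turn is at
least $D_\epsilon+\log(1-\eta)\ge D_\epsilon-2\eta$. Hence the relative entropy on
heads is at most
\begin{equation}\label{eq:heads}
D(\nu_1)-\bar D+9e^{-9\Lambda}.
\end{equation}

\emph{Step 4: the exchange.} Let $Q$ and $Q_i$ be the laws of $\sqrt v\,Y$ under $P_a$
and $P_i$. The exchange first forms $U+\sqrt v\,Y_i$, and then applies a Markov kernel
to this sum. By Proposition~\ref{prop:inv}, the kernel maps $\varphi*Q$ to $\varphi$.
So the relative entropy on tails is at most $D(\nu_1*Q_i\|\varphi*Q)$.

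Let $B_\epsilon$ be the uniform law on $\{0,\epsilon\}$. For a non-negative random
variable $F$, we have $\E F\log F-\E F\log\E F\ge\var\sqrt F$. Apply this with $F$
taking the values $f(z)$ and $f(z+\epsilon)$, with probabilities proportional to
$\varphi(z)$ and $\varphi(z+\epsilon)$. Integrating over $z$ gives
\[
D(\nu_1)-D(\nu_1*B_\epsilon\|\varphi*B_\epsilon)\ge
\int\frac{\varphi(z)\varphi(z+\epsilon)}{2(\varphi(z)+\varphi(z+\epsilon))}
\big(\sqrt{f(z+\epsilon)}-\sqrt{f(z)}\big)^2dz\ge\frac{\mathcal D_\epsilon}4 .
\]
A draw from $P_a$ can be produced by drawing $Y,\bar Y$ independently and keeping one
of them at random. Thus $Q$ is a mixture of translates of $B_\epsilon$, with
$\epsilon=\sqrt v\,|Y-\bar Y|$. By the spread condition, this $\epsilon$ lies in the
range of Step~2 with probability at least $\kappa$. For the other values we use data
processing. Joint convexity and \eqref{eq:fiber} now give, for $c_0$ small enough,
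\[
D(\nu_1*Q\|\varphi*Q)\le D(\nu_1)-4\theta v\,(D(\nu_1)-\bar D).
\]
Finally, $Q_i=\frac12(Q+\tilde Q)$, where $\tilde Q=2Q_i-Q$ is a probability law. By
data processing,
\[
D(\nu_1*\tilde Q\|\varphi*Q)\le D(\nu_1)+D(\tilde Q\|Q)\le D(\nu_1)+4\chi^2(P_i\|P_a).
\]
By convexity, the relative entropy on tails is at most
\begin{equation}\label{eq:tails}
D(\nu_1)-2\theta v\,(D(\nu_1)-\bar D)+2\chi^2(P_i\|P_a).
\end{equation}

Heads has probability $m^{-2}\ge\theta v$, and tails has probability at least $1/2$.
Averaging \eqref{eq:heads} and \eqref{eq:tails}, and using \eqref{eq:reset}, proves
the lemma.
\end{proof}

We now iterate. Call the sequence of indices $i_1,i_2,\dots$ and coins the
\emph{schedule}. It is independent of the responses, and it determines the matrix
$\Sigma_t$ after round $t$. Always $\Sigma_t\succeq mG^{-1}$. Define the decreasing
events
\[
\cE_t=\Big\{\sum_{r\le t}x_{i_r}x_{i_r}^T\preceq\frac G2\Big\}\cap
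\Big\{m^2\!\!\sum_{r\le t:\ \text{heads}}\!\!x_{i_r}x_{i_r}^T\preceq\frac G2\Big\},
\qquad\cE=\cE_N .
\]
After conjugation by $G^{-1/2}$, each of the two sums has mean at most $I/16$ and
terms of norm at most $1/m$. By the matrix Chernoff bound,
$\PP\,\cE^c\le2p\,2^{-m/2}\le\delta/2$. A dither subtracts
$\frac m{1+mv}x_ix_i^T$ from $\Sigma^{-1}$. Hence $\Sigma_t\preceq2mG^{-1}$ on
$\cE_t$.

Condition on the schedule up to round $t$, and suppose that $\cE_t$ holds. Let $\nu$
be the law of $\Sigma_t^{-1/2}(\xi-\beta^*)$, and put $\mathsf D_t=D(\nu)$. The state
$\xi$ is independent of the responses whose indices have not yet been drawn. For such
an index $i$, apply Lemma~\ref{lem:line} conditionally on the component orthogonal to
$e_i$. By the chain rule, the average of $\mathsf D_{t+1}$ over the coin is at most
\[
\mathsf D_t-\theta v_i\big(D(\nu)-D(\nu^{(i)})\big)+10e^{-9\Lambda}
+2\chi^2(P_i\|P_{a_i}).
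\]
For the other indices, $\mathsf D_{t+1}=\mathsf D_t$. On $\cE_t$, the indices not yet
drawn satisfy
\[
\sum_iv_ie_ie_i^T\succeq\tfrac12\Sigma_t^{1/2}G\Sigma_t^{1/2}\succeq\tfrac m2I .
\]
Averaging over $i$ and using Lemma~\ref{lem:BL}, we obtain
\[
\E[\mathsf D_{t+1}\mathbf 1_{\cE_{t+1}}]\le
\Big(1-\frac{\theta m}{2n}\Big)\E[\mathsf D_t\mathbf 1_{\cE_t}]
+10e^{-9\Lambda}+\frac{2\chi^2}n .
\]
Initially $\mathsf D_0=\sum_ia_i^2/(2m)\le n$. Since $\theta m\ge256\Lambda$,
\[
\E[\mathsf D_N\mathbf 1_{\cE}]\le ne^{-4\Lambda}+ne^{-9\Lambda}+\chi^2/8
\le\delta^2/4+\chi^2/8 .
\]
On $\cE$, the final addition of noise maps $N(\beta^*,\Sigma_N)$ to
$N(\beta^*,2mG^{-1})$, and it does not increase relative entropy. Convexity over the
schedules in $\cE$, together with $\PP\,\cE\ge1/2$, proves
Proposition~\ref{prop:robust}. Theorem~\ref{thm:main} follows. \qed

\section{Proofs of the Results in Section~\ref{sec:appl}}\label{app:appl}

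\subsection{Proof of Corollary~\ref{cor:eff}}
Here constants may depend on $h$ and $I$. We ignore observations with $x_i=0$. Put
$\Lambda=\log n$ and $\alpha=(\lev\cdot\Lambda^3)^{1/3}\to0$.

\emph{The estimator.} Assign the indices independently to three folds, with
probabilities $\alpha$, $\alpha$ and $1-2\alpha$. By the matrix Chernoff bounds, with
probability tending to one the Gram matrices $G_1,G_2$ of the first two folds lie
between $\alpha G/2$ and $2\alpha G$. Condition on such a split. These two folds have
leverage at most $2\lev/\alpha=o(\Lambda^{-3})$.

Run the algorithm on each of them, with $\delta=1/n$ and $m=C\Lambda$, and call the
outputs $\xi$ and $\xi'$. By Example~\ref{ex:general} and Theorem~\ref{thm:main}, at a
cost of $2/n$ in total variation we may assume that
\[
\xi\sim N(\beta^*,2mG_1^{-1}),\qquad\xi'\sim N(\beta^*,2mG_2^{-1}),
\]
independently of each other and of the third fold. Both covariances are at most
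$MG^{-1}$, where $M=4m/\alpha$. Note that $M^2\Lambda\,\lev=O(\alpha)\to0$.

From now on, sums run over the third fold. Let $v_i=2m\,x_i^TG_1^{-1}x_i\le M\lev$ and
$d_i=A''(a_i)$. Let $\hat d_i$ be the value of $A''$ at the point of $I$ nearest to
$\ip{x_i}{\xi'}$. Define
\[
\hat H=\sum_i\hat d_ix_ix_i^T,\qquad
R_i=Y_i-\mu_{v_i}(\ip{x_i}{\xi}+v_iY_i),\qquad
\hat\beta=\xi+\hat H^{-1}\sum_iR_ix_i .
\]
With probability tending to one, $\max_i|\hat d_i-d_i|^2\le CM\Lambda\,\lev$.
Condition on a value of $\xi'$ for which this holds. The $d_i$ are bounded above and
below, and $G_1+G_2\preceq4\alpha G$. Hence both $\hat H$ and $\sum_id_ix_ix_i^T$ lie
between $(1-o(1))H$ and $(1+o(1))H$. This proves the second assertion.

\emph{Expansion.} Put $Z_i=\ip{x_i}{\xi-\beta^*}$, $\varepsilon_i=Y_i-A'(a_i)$ and
$\gamma_i=w^T\hat H^{-1}x_i$. Since
$\ip{w}{\xi-\beta^*}=\sum_i\gamma_i\hat d_iZ_i$,
\begin{equation}\label{eq:expand}
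\ip{w}{\hat\beta-\beta^*}=\sum_i\gamma_i\varepsilon_i+\sum_i\gamma_iW_i,\qquad
W_i=(R_i-\varepsilon_i+d_iZ_i)+(\hat d_i-d_i)Z_i .
\end{equation}
The first sum has variance $(1+o(1))w^TH^{-1}w$. Also
$\norm\gamma^2\le Cw^TH^{-1}w$, and $\max_i\gamma_i^2\le C\lev\cdot w^TH^{-1}w$ by the
Cauchy--Schwarz inequality. The $\varepsilon_i$ have bounded third moments, so
Lyapunov's central limit theorem applies to this sum.

\emph{The remainder.} By Proposition~\ref{prop:inv}, $\E R_i=0$, and so $\E W_i=0$.
Put $S_i=Z_i+v_iY_i$. The first bracket in $W_i$ equals
\[
A'(a_i)+d_iZ_i-\mu_{v_i}(a_i+S_i).
\]
Choose $s_0>0$ so that the closed $s_0$-neighborhood $I'$ of $I$ lies in the interior
of $\{A<\infty\}$. By dominated convergence, $(v,t)\mapsto\mu_v(t)$ is twice
continuously differentiable on $[0,1]\times I'$, with $\mu_0=A'$. So on
$\{|S_i|\le s_0\}$ the bracket is at most $C(v_i+S_i^2+v_i|Y_i|)$ in absolute value.
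The complementary event has probability at most $C\,\E S_i^8\le Cv_i^4$. The bracket
also has a bounded fourth moment, because $\mu_{v_i}(a_i+S_i)=\E[Y_i\mid S_i]$. Its
second moment is therefore at most $Cv_i^2$, and
\[
\E W_i^2\le Cv_iM\Lambda\,\lev .
\]
Given $\xi$, the $W_i$ are independent, and $\E[W_i\mid\xi]$ is a centered function of
$Z_i$. The covariance matrix of $(Z_i)$ has norm at most $M$. The law of total variance
and Lemma~\ref{lem:var} give
\[
\var\sum_i\gamma_iW_i\le\sum_i\gamma_i^2\Big(1+\frac M{v_i}\Big)\E W_i^2
\le CM^2\Lambda\,\lev\,\norm\gamma^2=o(w^TH^{-1}w).
\]
Thus the second sum in \eqref{eq:expand} is negligible. \qed

\subsection{Proof of Corollary~\ref{cor:sparse}}
Here constants may depend on $B$. Put
\[
\Lambda=\log(np),\qquad\rho=\sqrt{s\Lambda/n},\qquad t=\Lambda^2/\sqrt n,\qquad
\delta=1/(np),\qquad T=\lceil\Lambda\rceil .
\]
We grow a candidate set in $T$ stages, leaving the current candidates unpenalized as
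in multi-stage convex relaxation \cite{Zhang2013}. In each stage,
Proposition~\ref{prop:robust} lets us replace the logistic model by a linear one. Each
of the finitely many estimates used in a stage fails with probability
$O(\Lambda^{-2})$. Hence all of them hold together with probability tending to one.

\emph{Step 1: a pilot and the folds.} On half of the data, $\ell_1$-regularized
logistic regression gives $\beta^0$ with $\norm{\beta^0-\beta^*}\le C\rho$, with
probability tending to one \cite{Negahban2012}, \cite[Ch.~9]{Wainwright2019}.
Condition on $\beta^0$. From the other half, keep the observations with
$|\ip{x_i}{\beta^0}|\le L_0$. If the constant $L_0$ is large, an observation is kept
with probability at least $1/2$. The kept covariates are then i.i.d.\ and
sub-Gaussian. Their second moment matrix is at least $I/(2B)$, by the Cauchy--Schwarz
inequality. The conditional law of the responses is unchanged.

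Form $2T+1$ folds of kept observations, each of size $n_0\asymp n/\Lambda$. With
probability at least $1-2e^{-cn_0}$, the design matrix $X$ of a fold satisfies
\begin{equation}\label{eq:RE}
c\norm u^2-\frac{C\Lambda}{n_0}\norm u_1^2\le\frac{\norm{Xu}^2}{n_0}
\le C\norm u^2+\frac{C\Lambda}{n_0}\norm u_1^2\qquad\text{for all }u\in\R^p .
\end{equation}
This is proved in \cite{Loh2012} for centered rows. Multiplying the rows by random
signs centers them without changing $X^TX$. In addition, for any $u$ and any set $\cC$
of size at most $3s$ that are independent of the fold, sub-Gaussian tail bounds give
\begin{equation}\label{eq:sup}
\max_i|\ip{x_i}{u}|\le C\sqrt\Lambda\,\norm u,\qquad
\max_i\norm{(x_i)_\cC}^2\le Cs\Lambda .
\end{equation}

For a candidate set $\cC$, let $\omega=\beta^*_{\cC^c}$ be the omitted part of
$\beta^*$. Subvectors are padded with zeros where necessary. Start with
$\cC=\{1\}\cup\{j:|\beta^0_j|>t\}$. Since $\beta_{\min}\ge2t$, we have
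$\norm\omega\le2\norm{\beta^0-\beta^*}\le C\rho$. Moreover, $\cC$ has at most
$1+C\rho^2/t^2=1+o(s)$ elements outside the support. We now describe a stage that
starts with $|\cC|\le3s$ and $\norm\omega\le C\rho$.

\emph{Step 2: a nearly Gaussian estimate.} Run the algorithm on the columns $\cC$ of a
fresh fold, with $L=L_0+2$ and $m=C\Lambda$. By \eqref{eq:RE} and \eqref{eq:sup}, the
Gram matrix $G$ of these columns is at least $cn_0I$, and the leverage is at most
$Cs\Lambda/n_0=o(m^{-3})$. Also $|\ip{x_i}{\omega}|\le1/2$ and
$|\ip{x_i}{\beta^*_\cC}|\le L$ for all $i$. The likelihood ratio between the true law
of $Y_i$ and its law under $\beta^*_\cC$ lies between $e^{-|\ip{x_i}{\omega}|}$ and
$e^{|\ip{x_i}{\omega}|}$. So Proposition~\ref{prop:robust} applies with parameter
$\beta^*_\cC$ and $\chi^2\le Cn_0\norm\omega^2$.

Put $\Sigma=2mG^{-1}$, so that $\norm\Sigma\le C\Lambda/n_0$. Condition on $\cE$. By
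the transport inequality and Markov's inequality, the output can be written as
\begin{equation}\label{eq:couple}
\xi=\beta^*+Z+\Delta,\qquad Z\sim N(0,\Sigma),\qquad
\norm\Delta\le C\Lambda^{3/2}(\norm\omega+\delta),
\end{equation}
where the last bound fails with probability at most $\Lambda^{-2}$. The vector
$\Delta$ includes the term $-\omega$ and is $4s$-sparse. The pair $(Z,\Delta)$ is
independent of the later folds.

\emph{Step 3: a linear model.} Take another fresh fold, with design matrix $X$. Put
$v_i=(x_i)_\cC^T\Sigma(x_i)_\cC\le Cs\Lambda^3/n$ and
\[
F_i(y,u)=u+\frac{y-\sig(u+v_i(y-\frac12))}{\sig'(\ip{x_i}{\beta^0})},\qquad
V_i=F_i(Y_i,\ip{x_i}{\xi}).
\]
The denominator is at least $\sig'(L_0)$. Hence
\begin{equation}\label{eq:Lip}
|\partial_uF_i(y,u)|\le C\min\{1,\;|u-\ip{x_i}{\beta^0}|+v_i\}.
\end{equation}
Write $V=X\beta^*+W+E$, where
$W_i=F_i(Y_i,\ip{x_i}{\beta^*+Z})-\ip{x_i}{\beta^*}$ and $E$ is the rest.

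Given the designs, $\E W=0$ by Proposition~\ref{prop:inv}. Fix $\gamma\in\R^{n_0}$.
Given $Z$, the sum $\ip{\gamma}{W}$ has independent terms, with ranges of length at
most $C|\gamma_i|$. Its conditional mean is a Lipschitz function of $\Sigma^{-1/2}Z$,
with constant $C\norm\gamma\,\norm{X_\cC\Sigma^{1/2}}\le C\sqrt\Lambda\norm\gamma$.
By Hoeffding's inequality and Gaussian concentration, $\ip{\gamma}{W}$ is sub-Gaussian
with variance proxy $C\Lambda\norm\gamma^2$. Let $\Pi$ project onto the orthogonal
complement of the columns of $X_\cC$. A union bound over the columns gives
\[
\norm{X^T\Pi W}_\infty/n_0\le\tau/2,\qquad\tau:=C\Lambda^{3/2}/\sqrt n .
\]

By \eqref{eq:sup} and \eqref{eq:couple}, each of $|\ip{x_i}{Z}|$,
$|\ip{x_i}{\Delta}|$, $|\ip{x_i}{\beta^*-\beta^0}|$ and $v_i$ is at most
$C\sqrt{s\Lambda^5/n}$. So \eqref{eq:Lip} gives
$|E_i|\le C\sqrt{s\Lambda^5/n}\,|\ip{x_i}{\Delta}|$. With \eqref{eq:RE}, this yields
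\[
\bar e:=\norm E/\sqrt{n_0}\le C\sqrt{s\Lambda^8/n}\,(\norm\omega+\delta)
=o(\norm\omega+\delta).
\]

\emph{Step 4: enlarging the set.} Let $\hat\omega$ minimize
$\frac1{2n_0}\norm{\Pi(V-Xu)}^2+\tau\norm u_1$ over $u$ supported on $\cC^c$. Put
$d=\hat\omega-\omega$, and let $k$ be the number of non-zero entries of $\omega$.
Then $k\le\min\{s,\norm\omega^2/t^2\}$. Comparing the objective at $\hat\omega$ and at
$\omega$ gives
\[
\frac{\norm{\Pi Xd}^2}{4n_0}+\frac\tau2\norm d_1\le2\tau\sqrt k\,\norm d+\bar e^2 .
\]
We have $\Pi Xd=X(d+u)$ for some $u$ supported on $\cC$. Since $s\Lambda/n_0\to0$,
\eqref{eq:RE} gives
$\norm{\Pi Xd}^2/n_0\ge c\norm d^2-C(\Lambda/n_0)\norm d_1^2$. By the last display and
$\tau^2\ge\Lambda/n_0$, the subtracted term is at most $o(\norm d^2)+C\bar e^4$. As
$\bar e\le1$ and $\tau=o(t)$, we conclude that
\[
\norm d\le C(\tau\sqrt k+\bar e)=o(\norm\omega+\delta).
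\]

Add to $\cC$ every $j$ with $|\hat\omega_j|>t$. If $\omega=0$, then $\norm d<t$ and
nothing is added. Otherwise $\norm\omega\ge2t$ and $\norm d\le\norm\omega/4$. Every
coordinate that is still omitted satisfies $|\omega_j|\le2|d_j|$, so $\norm\omega$ is
at least halved. At most $\norm d^2/t^2$ indices outside the support are added. Over
all stages these number $O(\rho^2/t^2)=o(s)$, so the bound $|\cC|\le3s$ is maintained.

\emph{Step 5: selection.} After $T$ stages, $\norm\omega\le C2^{-T}\rho<t$, and so
$\omega=0$. The model on $\cC$ is now correctly specified. Apply
Corollary~\ref{cor:fixed} to the columns $\cC$ of the last fold. Its thresholds are at
most $C\Lambda^{3/2}/\sqrt n<t$, so it recovers $\mathrm{sign}\,\beta^*$. \qed

\subsection{Proof of Corollary~\ref{cor:sk}}
Let $F_k=\eta_k+\sum_jJ_{kj}\sigma_j$. Given $\sigma_{-k}$, the response
$(1+\sigma_k)/2$ follows a logistic model with covariate $x=(\sigma_{-k},1)$ and
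natural parameter $2F_k$. We check the conditions of Theorem~\ref{thm:main} for each
of these $p$ regressions. Put $\Lambda=\log(np/\delta)$ and
$t=C(B^2+B\sqrt\Lambda)$.

\emph{Natural parameters.} As in \cite{Chandrasekaran2024}, we use the randomness of
$J$ to bound the local fields. Let $\pi_k$ be the model with spin $k$ deleted, which is
independent of row $k$ of $J$. The law of $\sigma_{-k}$ has density
$\cosh F_k/\E_{\pi_k}\cosh F_k\le e^{|F_k|}$ with respect to $\pi_k$. For fixed
$\sigma$, the variable $F_k-\eta_k$ is sub-Gaussian over $J$, with variance proxy
$B^2$. By the Cauchy--Schwarz inequality,
\[
\E\,\PP_J\{|F_k|>t\}\le2\exp\Big(B+B^2-\frac{(t-B)^2}{4B^2}\Big)\le\frac\delta{20np}.
\]
By a union bound and Markov's inequality, the following hold with probability at least
$1-\delta/5$. All $np$ observed fields are at most $t$ in absolute value, and $J$
satisfies $\PP_J\{|F_k|\le t\}\ge1/2$ for every $k$. The bound for matrix Gaussian and
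Rademacher series \cite{Tropp2012} gives
$\PP\{\norm J\ge u\}\le2pe^{-u^2/(2B^2)}$. So $\norm J\le CB\sqrt\Lambda$ with
probability at least $1-\delta/5$.

\emph{The covariance.} Fix $J$ with these two properties, and take expectations under
$\PP_J$. Put $\psi_k=\sigma_k-\tanh F_k$ and $S_k=\sech^2F_k$, so that
$\E S_k\ge e^{-2t}/2$. For a function $f$ of the spins, let $\partial_jf$ be half the
difference between its values at $\sigma_j=1$ and $\sigma_j=-1$. Conditioning on
$\sigma_{-j}$ shows that $\E[\psi_jf]=\E[S_j\,\partial_jf]$. In particular,
$\E\psi_j=0$ and, for $u\in\R^p$,
\[
\E[\ip{u}{\sigma}\ip{u}{\psi}]=\sum_ku_k^2\,\E S_k\ge\tfrac12e^{-2t}\norm u^2 .
\]
For $j\ne k$ we have $|\partial_j\tanh F_k-J_{jk}S_k|\le J_{jk}^2$, because $\sech^2$
is $1$-Lipschitz. Hence $|\E\psi_j\psi_k+J_{jk}\E S_jS_k|\le J_{jk}^2$. Since
$\E\psi_k^2\le1$, $0\le S_k\le1$ and $\sum_jJ_{jk}^2\le\norm J^2$, it follows that
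\[
\E\ip{u}{\psi}^2\le(1+\norm J+\norm J^2)\norm u^2 .
\]
The last two displays and the Cauchy--Schwarz inequality give
$\mathrm{Cov}(\sigma)\succeq\lambda I$, with $\lambda\ge e^{-Ct}$.

\emph{Leverage.} Let $M=\E xx^T$. By block inversion, $x^TM^{-1}x\le1+4p/\lambda$ for
every possible $x$, and $(M^{-1})_{jj}\le1/\lambda$ for each spin coordinate $j$. If
$n\ge\Xi p$, the matrix Chernoff bound gives $G\succeq nM/2$ for all $p$ regressions,
with probability at least $1-\delta/5$. On this event, $\lev\le e^{Ct}p/n$ and
$(G^{-1})_{jj}\le e^{Ct}/n$.

For regression $k$, the bounds on the fields and on $G$ depend only on $J$ and on its
own design. Conditionally on these, apply Theorem~\ref{thm:main} with $L=2t$, error
$\delta/(5p)$ and $m=e^{Ct}$, as Example~\ref{ex:logit} permits. The leverage condition
holds if the constant in $\Xi$ is large enough. Let $\hat J_{kj}$ be half of the
corresponding coordinate of the output. A Gaussian union bound over the entries, with
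total failure probability $\delta/5$, completes the proof. \qed

\end{document}
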